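# A direct transition from many-body localization to thermalization in a periodically driven chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study periodically driven spin chains with independent random bonds. The logarithm of the inverse bond strength has a power-law tail with exponent $a$. The drive consists of an arbitrary local part and of arbitrarily weak random pulses that decay with their range. We prove that there are two phases, which meet at $a=1$. (i) For $a<1$ the chain is many-body localized (MBL): it has a complete set of local integrals of motion, and all Floquet eigenstates obey an area law. (ii) For $a>1$, provided the pulses decay at a small enough exponential rate, the eigenstates obey a volume law. If the decay is slower than exponential, they have the Page entropy density and satisfy the eigenstate thermalization hypothesis (ETH). In that case the local memory also vanishes continuously at $a=1$, where the entanglement fluctuations are of the order of the system size. No assumption on level statistics is made.

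**Introduction.** An isolated many-body system can behave in two very different ways at long times. It can act as its own bath, in which case its eigenstates look locally thermal [1]. With quenched disorder it can instead be many-body localized [2], and then an extensive set of local integrals of motion (LIOMs) preserves a memory of the initial state [3].

Ponte, Papić, Huveneers and Abanin [4] and Lazarides, Das and Moessner [5] found numerically that both behaviours occur under periodic driving. The relevant object is then the Floquet operator $F$, which evolves the system through one period:
$$F=\sum_\alpha e^{i\theta_\alpha}|\psi_\alpha\rangle\langle\psi_\alpha| .$$
The data of Ref. [4] showed an area-law phase and an infinite-temperature phase, and suggested that one passes directly into the other. A perturbative theory of the localized phase followed [6]. Later simulations showed that finite-size drifts make the transition hard to locate [7].

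In this paper we prove such a phase diagram for a class of driven chains with independent disorder. We establish both phases, show that they are separated by a single point, and describe the behaviour at that point. The critical point does not depend on the strength, frequency or shape of the local drive.

Earlier rigorous work on chains concerns the localized side. For static chains, MBL follows from an assumption of limited level attraction [8–10]. The closest result is that of Borgnia et al. [10], who remove this assumption for a static Ising chain with a heavy-tailed distribution of weak bonds. Localization is also proved for the quantum sun model [11] and for a constrained chain [12], where the delocalized phase is left open. Results on both sides of a transition exist for ultrametric random matrices [13]. We know of no earlier proof of a direct MBL–ETH transition in a spin chain with independent disorder, static or driven.

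**Model.** We take an open chain of $L$ spins $1/2$. The bond $b$ joins sites $b$ and $b+1$ and has strength $w_b=e^{-R_b}$. The $R_b\ge0$ are independent, with
$$\mathbb P(R_b>r)=(1+r)^{-a},\qquad a>0 .$$
For an interval $I$, let $w_I$ be the smallest $w_b$ inside $I$, with $w_I=1$ for a single site.

Each period has two parts. In the first, the chain evolves for a time $T$ under
$$H(t)=\sum_I w_I V_I(t),\qquad \sum_{I\supset\{b,b+1\}}\int_0^T\|V_I(t)\|\,dt\le \bar V\quad\text{for all } b,$$
where $V_I$ is Hermitian and supported in $I$. The $V_I$ are otherwise arbitrary, and may be random if they are independent of the remaining disorder. The kicked XXZ protocol of Ref. [4], with its bond terms multiplied by $w_b$, is an example for all values of its parameters.

In the second part, each interval $I$ receives a pulse $B_I$. Given the bonds, the pulses are independent. Each is distributed as Brownian motion on the unitary group of $I$, stopped at time
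$$\gamma_I=\big(f(|I|)\,w_I\big)^2 .$$
In the normalization of Sec. I below, $\|B_I-1\|$ is of order $f(|I|)w_I$. The pulses are drawn once and repeated in every period. They act in order of increasing length, and those of length $\ell$ act in $\ell$ layers of disjoint intervals. Thus
$$F=\Big(\prod_I B_I\Big)\,\mathcal T e^{-i\int_0^TH(t)dt}.$$
We assume
$$0<f\le1,\qquad \sum_\ell \ell f(\ell)<\infty,\qquad \varepsilon:=\limsup_{\ell\to\infty}\frac{\ln (1/f(\ell))}{\ell}<\infty .$$
Examples are $f=f_0e^{-\varepsilon\ell}$ with $\varepsilon>0$, and $f=f_0e^{-\sqrt\ell}$, which has $\varepsilon=0$. The prefactor $f_0$ may be arbitrarily small.

Constants $C,c>0$ may depend on $a$, $f$ and $\bar V$, but not on $L$ or on the position. All proofs are in the Supplemental Material.

**Properties of Floquet eigenstates.** The spectrum of $F$ is almost surely simple. Let $S_A$ be the von Neumann entropy of a set of sites $A$. Let $\langle\cdot\rangle$ be the average over the disorder and over a uniformly chosen eigenstate. To test the ETH we compare the reduced state $\omega_{x,\ell}$ of the sites $x,\dots,x+\ell-1$ with the infinite-temperature state:
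$$\mathcal E_\ell=\frac1L\sum_x\big\langle\|\omega_{x,\ell}-2^{-\ell}\mathbb 1\|_1^2\big\rangle .$$

**Theorem 1.**

*(i) Let $a<1$. Then $\mathbb E\max_\alpha S_{[1,x]}(\psi_\alpha)\le C$ for all $L$ and $x$. With probability at least $c$, a given spin has polarization at least $9/10$ in every eigenstate. In particular $\mathcal E_1\ge c$.*

*(ii) Let $a>1$. There is a universal constant $C_0$ such that, uniformly over sets with $|A|\le L/2$ and for each fixed $\ell$,*
$$\langle S_A\rangle\ge|A|\ln2-C_0\varepsilon L-o(L),\qquad \mathcal E_\ell\le C_0\,\ell\,\varepsilon+o(1).$$

*(iii) Let $a=1$ and $\varepsilon=0$, and let $\bar S$ be the half-chain entropy averaged over the eigenstates of one sample. For every $\delta>0$, the events $\bar S\le\delta L$ and $\bar S\ge(\frac12\ln2-\delta)L$ both have probabilities bounded away from zero as $L\to\infty$.*

For exponentially decaying pulses with $C_0\varepsilon<\frac12\ln2$, the area law therefore turns into a volume law exactly at $a=1$. For $\varepsilon=0$ and $a>1$, almost all eigenstates have the Page entropy [14] to leading order and are locally at infinite temperature.

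For $\varepsilon=0$, the standard deviation of $\bar S$ is $O(1)$ when $a<1$, of order $L$ when $a=1$, and $o(L)$ when $a>1$. This is the peak in the entanglement fluctuations that is used to locate the transition numerically [4,15].

The critical value has a simple heuristic explanation, similar to the avalanche criterion [16]. The weakest of $n$ bonds has strength about $e^{-n^{1/a}}$, while the level spacing of $n$ spins is about $2^{-n}$. The two are comparable, on a logarithmic scale, only for $a=1$.

**Dynamics.** Time $t$ now counts periods. We average over it with the weight
$$p_h(t)=(1-q)q^t,\qquad q=(1-h)^2,$$
whose mean is of order $1/h$. Some of the statements below need the condition
$$\ln(1/f(\ell))=o(\ell^{1/a}).\tag{1}$$
At $a=1$ this just says that $\varepsilon=0$.

*Local observables.* With $\overline{\rm tr}$ the normalized trace, the memory of site $x$ and its chain average are
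$$m_x(h)=\sum_{\mu}\sum_{t\ge0}p_h(t)\,\overline{\rm tr}\big[F^{-t}\sigma_x^\mu F^t\sigma_x^\mu\big],\qquad \bar m_L(h)=\frac1L\sum_x\mathbb E\,m_x(h),$$
where $\mu$ runs over the three spin components. We take the thermodynamic limit first and define
$$m(a)=\lim_{h\to0}\limsup_{L\to\infty}\bar m_L(h).$$

**Theorem 2.** *If $a<1$, then $\bar m_L(h)\ge c$ for all $L$ and $h$. If $a\ge1$ and (1) holds, then $m(a)=0$. If $\varepsilon=0$, then $m(a)\to0$ as $a\to1$.*

Thus $m$ is an order parameter that vanishes continuously at the transition.

*Entanglement growth.* Weak bonds are known to slow the spreading of entanglement and of operators [17]. Here they fix the growth law of the half-chain entropy $S(t)$.

**Theorem 3.** *For every $a$ and every fixed initial product state,*
$$\mathbb E\,S(t)\le C(1+\ln t)^a,\qquad t\ge1 .$$
*If $a\ge1$ and (1) holds, the exponent is sharp. The average of $S(t)$ over the disorder, over initial $\sigma^z$ configurations and over $t$ with weight $p_h$ is at least $c\,(\ln\frac1h)^a$, for small $h$ and $L\ge C(\ln\frac1h)^a$.*

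Under (1), the growth is logarithmic at the critical point and faster in the thermal phase. In the MBL phase it is slower than logarithmic.

**Local integrals of motion and effective description.** For $a<1$ we can derive the effective model that was proposed in Ref. [4]. Put $\nu=(1+2a)/3<1$.

**Theorem 4.** *Let $a<1$. There are a unitary $U$, with $U^\dagger FU$ diagonal in the $\sigma^z$ basis, and random lengths $\ell_x$ with $\mathbb P(\ell_x>\ell)\le Ce^{-c\ell^{c}}$, such that the following hold for all $r\ge\ell_x$.*

*(i) For any operator $O$ on site $x$, both $UOU^\dagger$ and $U^\dagger OU$ are within $C\|O\|e^{-cr^{1/\nu}}$ in norm of operators supported in $[x-r,x+r]$.*

*(ii) $F=\exp(-i\sum_JE_J)$, where $J$ runs over intervals and $E_J$ is a real function of the operators $\tau_y^z=U\sigma_y^zU^\dagger$ with $y\in J$. The terms with $x\in J\not\subset[x-r,x+r]$ have total norm at most $Ce^{-cr^{1/\nu}}$.*

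The $\tau^z_x$ commute with one another and with $F$, and their eigenvalues $\pm1$ label all the eigenstates. They form a complete set of LIOMs.

**Discussion.** We have shown that a driven chain with independent disorder can pass from full MBL to thermal eigenstates at a single point. Both phases are stable under any change of the $V_I$ that keeps $\bar V$ finite.

The results have the following limits.

- They do not settle the uniform-bond model simulated in Ref. [4]. Our transition is tuned by the bond disorder, not by the kick strength, and the proofs of both phases use the random pulses.
- Theorem 1(ii) uses the pulse that spans the whole chain. Theorems 2 and 3 use only pulses whose length does not grow with $L$.
- For $\varepsilon>0$ the ETH is proved only up to an error of order $\varepsilon$.
- We prove neither Poisson nor Wigner–Dyson level statistics, and no lower bound on entanglement growth for $a<1$.

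It would be interesting to know whether the threshold stays at $a=1$ for generic nearest-neighbour drives.

---

# Supplemental Material

Sections I and II contain estimates valid for all $a$. Section III treats the localized phase, Secs. IV and V the thermal phase and the critical point, and Sec. VI the dynamics.

We condition on the $V_I$ throughout. We write $\mathbb P_R$ and $\mathbb E_R$ for probability and expectation given the bonds. Constants in such conditional estimates do not depend on $a$.

## I. Pulses and cuts

Let $T_j$ be a Hilbert–Schmidt (HS) orthonormal basis of the Hermitian $D\times D$ matrices, and let $\beta_j$ be independent standard Brownian motions. Brownian motion on $U(D)$ is defined by
$$dB_u=i\,dW_u\,B_u-\tfrac12B_u\,du,\qquad W_u=D^{-1/2}\sum_jT_j\beta_j(u),\qquad B_0=1 .$$
Its generator is $\Delta/2D$ in the HS metric, and $dW\,X\,dW=\overline{\rm tr}(X)\,du$. We always have $\gamma\le1$.

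**Lemma 1.** *If $\Phi$ is real and $\Lambda$-Lipschitz in the HS norm, then*
$$\mathbb P\big(|\Phi(B_\gamma)-\mathbb E\Phi(B_\gamma)|>y\big)\le2e^{-Dy^2/(2\gamma\Lambda^2)} .$$
*Moreover, $\mathbb E\|B_\gamma-1\|\le C\sqrt\gamma$.*

*Proof.* The martingale $\mathbb E[\Phi(B_\gamma)\mid B_u]$ is a $\Lambda$-Lipschitz function of $B_u$, because the HS norm is unitarily invariant. Its quadratic variation is therefore at most $\Lambda^2\gamma/D$, which gives the first claim.

Apply this to ${\rm Re}\langle\phi|B_\gamma|\chi\rangle$, with $\phi,\chi$ in a $1/4$-net of the unit sphere having at most $9^{2D}$ points. Since $\mathbb EB_\gamma=e^{-\gamma/2}$,
$$\mathbb P(\|B_\gamma-e^{-\gamma/2}\|>2y)\le2\cdot9^{4D}e^{-Dy^2/2\gamma}.$$
Integrating over $y$ gives the second claim. ∎

For an interval $J$, let $F_J$ be the Floquet operator built from the terms supported in $J$. The longest pulse acts last, so $F_J=B_JG$ with $G$ independent of $B_J$ given the bonds.

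To *cut* a bond is to delete all terms that cross it. Cutting a set of bonds turns $F_J$ into the tensor product of the Floquet operators of the pieces. By Duhamel's formula and Lemma 1, this changes the operator in norm by at most
$$\sum_{b\ \rm cut}w_bX_b,\qquad X_b=\bar V+w_b^{-1}\!\!\sum_{I\supset\{b,b+1\}}\!\!\|B_I-1\|,\qquad \mathbb E_RX_b\le C.\tag{S1}$$

We use two standard facts.

*Perturbation of eigenvectors.* Let ${\rm gap}(F)$ be the least distance between two eigenvalues of a unitary $F$. Suppose $F'$ is unitary and $d=\|F-F'\|\le{\rm gap}(F)/4$. Integrating the resolvents over circles of radius ${\rm gap}(F)/2$ matches the eigenvalues one to one, within distance $d$. The matched unit eigenvectors, with suitable phases, satisfy
$$\|\psi-\psi'\|\le 8d/{\rm gap}(F).\tag{S2}$$

*Entropy bounds.* Let $p_1\ge p_2\ge\dots$ be the Schmidt weights of a state, and put $\pi_r=p_1+\dots+p_r$. Then
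$$(1-\pi_r)\ln r\le S\le\ln\frac{\pi^2}6+2\sum_ip_i\ln i.\tag{S3}$$
The lower bound uses $p_i\le1/r$ for $i>r$. The upper bound is Gibbs' inequality with weights proportional to $i^{-2}$. Also, $\pi_r$ is the largest squared overlap of the state with a unit vector of Schmidt rank at most $r$.

## II. Level spacings

We use Hamilton's matrix Harnack inequality [18]. On a compact manifold with nonnegative sectional curvature and parallel Ricci tensor, a positive solution of $\partial_sp=\Delta p$ satisfies ${\rm Hess}\ln p\ge-1/(2s)$. The group $U(D)$ with the HS metric is such a manifold. Taking $s=\gamma/2D$, the density $p$ of $B_\gamma$ obeys
$$(\ln p)''\ge-D/\gamma$$
along every unit-speed geodesic.

**Lemma 2.** *Let $F=B_\gamma G$ with $G$ a fixed unitary. For every real $y$ and every $\delta>0$,*
$$\mathbb P\big(|e^{i\theta_\alpha}-e^{i(\theta_\beta+y)}|<\delta\ \text{for some }\alpha\ne\beta\big)\le CD^5\delta/\sqrt\gamma .$$

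*Proof.* Label the eigenvalues in random order. Condition on all eigenprojections and on $\theta_2,\dots,\theta_D$. By Weyl's integration formula, $\theta_1$ has density proportional to $e^{\varphi}Q$, where
$$\varphi(\theta)=\ln p\big(F(\theta)G^{-1}\big),\qquad Q(\theta)=\prod_{\beta\ge2}|e^{i\theta}-e^{i\theta_\beta}|^2,$$
and $F(\theta)$ is $F$ with $\theta_1$ replaced by $\theta$. The curve $F(\theta)G^{-1}$ is a unit-speed geodesic, so $\varphi''\ge-D/\gamma$.

Fix $\theta_0$ and put $s=\sqrt{\gamma/D}$. On one of the two intervals of length $s$ that end at $\theta_0$, the linear term in the Taylor expansion of $\varphi$ is nonnegative. On that interval $\varphi\ge\varphi(\theta_0)-\frac12$.

Substitute $v=\tan\frac{\theta-\theta_0}2$. Then $Q=\tilde Q(v)/(1+v^2)^{D-1}$, where $\tilde Q\ge0$ is a polynomial of degree less than $2D$. On our interval $|v|\le s$, so $(1+v^2)^{D-1}\le e$. By Markov's inequality for the derivative of a polynomial, $\tilde Q$ is at least half its maximum on a subinterval of length $cs/D^2$. Hence
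$$\int e^\varphi Q\,d\theta\ge c\,sD^{-2}e^{\varphi(\theta_0)}Q(\theta_0).$$
So the conditional density of $\theta_1$ is at most $CD^{5/2}/\sqrt\gamma$ everywhere. Summing over pairs of labels proves the lemma. ∎

In particular the spectrum is almost surely simple. The bound of Lemma 2 is proportional to the inverse strength of the weakest bond, with power exactly one. This allows us to combine it with cutting.

**Lemma 3.** *There is a constant $K$ with the following property. Let $|J|\le n$ and $r\ge0$, and suppose that no bond inside $J$ has $R_b\in(r,r+Kn]$. Then*
$$\mathbb P_R\big({\rm gap}(F_J)<e^{-r-Kn}\big)\le Ce^{-n}.$$

*Proof.* Choose $C_1$ with $f(\ell)\ge e^{-C_1\ell}$ for all $\ell$, and put $K=C_1+9$. Cut all bonds with $R_b>r+Kn$. The pieces are independent, and the longest pulse of each has $\sqrt\gamma\ge e^{-r-C_1n}$.

Two distinct eigenstates of the tensor product differ in some piece, of size $n'$ say. Given the other pieces, their contribution to the phase difference takes at most $4^{n-n'}$ values. By Lemma 2, the tensor product has gap less than $\delta$ with probability at most $Cn2^{5n}\delta e^{r+C_1n}$. For $\delta=e^{-r-(C_1+5)n}$ this is at most $Ce^{-n}$.

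By (S1), we also have $\sum_bX_b\le e^{2n}$ except with probability $Ce^{-n}$. Restoring the cut bonds then moves each eigenvalue by at most $e^{-r-Kn+2n}\le\delta/4$. This leaves a gap of at least $\delta/2\ge e^{-r-Kn}$. ∎

## III. Local integrals of motion

As in the static construction of Ref. [10], we restore the bonds in order of decreasing strength. Lemma 3 is what makes the procedure converge for every $a<1$.

*Proof of Theorem 4.* Put
$$\eta=\frac{1-a}3,\qquad \rho_k=2^k,\qquad n_k=\lceil\rho_k^{\nu}\rceil .$$
Note that $\nu=a+\eta$ and $1-\nu=2\eta$.

For $k\ge0$, let $F^{(k)}$ be $F$ with all bonds $R_b>\rho_k$ cut. In $F^{(-1)}$ every bond is cut. Call the pieces of $F^{(k)}$ the $k$-blocks, and let $J_k(x)$ be the one that contains $x$. For a $(k+1)$-block $J$, let $F'_J$ be the tensor product of the Floquet operators of the $k$-blocks inside $J$.

**Construction.** Let $U_{-1}$ be a product of one-site unitaries that diagonalizes $F^{(-1)}$. Put
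$$U_{k+1}=W_kU_k,\qquad W_k=\bigotimes_JW_J,$$
where $J$ runs over the $(k+1)$-blocks. Here $W_J$ maps the eigenbasis of $F'_J$ already constructed to an eigenbasis of $F_J$. We use the matching (S2) whenever it applies, and take $W_J=1$ if $F'_J=F_J$. Then $U_k$ is a tensor product over the $k$-blocks and diagonalizes $F^{(k)}$. For large $k$ nothing is cut and $U_k$ stops changing. This defines $U$.

**Good steps.** Call step $k$ *good at $x$* if $J=J_{k+1}(x)$ satisfies
$$J\subset[x-n_k,x+n_k],\qquad{\rm gap}(F_J)\ge e^{-\rho_k/2},\qquad\|F_J-F'_J\|\le e^{-7\rho_k/8}.$$
For $k$ above a constant $k_0$, a good step has, by (S2) and $\nu<1$,
$$\|W_J-1\|\le8\cdot2^{|J|/2}e^{-3\rho_k/8}\le e^{-\rho_k/4}.\tag{S4}$$

We bound the probability that each of the three conditions fails. Put $n=2n_k+1$.

1. The first condition fails only if $n_k$ consecutive bonds on one side of $x$ all have $R_b\le2\rho_k$. This has probability at most $2e^{-c\rho_k^\eta}$.

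2. The number of bonds in $[x-n_k,x+n_k]$ with $R_b>\rho_k/4$ is binomial with mean $O(\rho_k^\eta)$. It is at most $C\rho_k^\eta$, except with probability $e^{-c\rho_k^\eta}$. The range $[\rho_k/4,\rho_k/2]$ contains at least $c\rho_k^{2\eta}$ disjoint windows $(r,r+Kn]$. For $k\ge k_0$, one of them therefore contains none of these $R_b$. Lemma 3 then gives the second condition, except with probability $Ce^{-n}$.

3. By (S1), when the first condition holds the third fails with probability at most $Cne^{-\rho_k/8}$.

Let $k(x)$ be the least $k\ge k_0$ such that all steps from $k$ on are good at $x$. Summing over steps,
$$\mathbb P(k(x)>k)\le Ce^{-c\rho_k^\eta}.\tag{S5}$$
The length $\ell_x=n_{k(x)}$ then has the stated tail.

**Locality.** Given $r\ge\ell_x$, take the largest $k$ with $n_k\le r$. Then $k\ge k(x)$, $J_{k+1}(x)\subset[x-r,x+r]$ and $\rho_k\ge cr^{1/\nu}$. Write $U=\tilde UU_k$ with $\tilde U=\cdots W_{k+1}W_k$.

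An operator $O'$ supported in $J_k(x)$ commutes with every factor of $W_j$, $j\ge k$, except $W_{J_{j+1}(x)}$. By (S4), conjugation by $\tilde U$ or by $\tilde U^\dagger$ changes $O'$ by at most
$$2\|O'\|\sum_{j\ge k}e^{-\rho_j/4}\le C\|O'\|e^{-\rho_k/4}.$$
Hence $UOU^\dagger$ is that close to $U_kOU_k^\dagger$, and $U^\dagger OU$ is that close to $U_k^\dagger OU_k$. Both approximations are supported in $J_k(x)$. This proves (i).

**Effective Hamiltonian.** The operator $\Lambda_k=U_k^\dagger F^{(k)}U_k$ is diagonal. So $\Lambda_{k+1}\Lambda_k^\dagger$ is a product, over the $(k+1)$-blocks, of diagonal unitaries $e^{-i\tilde E_J}$, where we take the principal logarithm. At a good step,
$$\|e^{-i\tilde E_J}-1\|=\|W_J^\dagger F_JW_J-F'_J\|\le3e^{-\rho_k/4}.$$
Multiply these factors over all $k$, include the one-site phases of $\Lambda_{-1}$, and conjugate by $U$. With $k$ chosen from $r$ as above, a term with $x\in J\not\subset[x-r,x+r]$ comes from a step $j>k$, which is good at $x$. This proves (ii). ∎

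*Proof of Theorem 1(i).* The area law follows from the locality of $U$, as expected [10,19]. Every eigenstate has the form $\tilde UU_k|s\rangle$, with $s$ a spin configuration.

Remove the factors $W_{J_{j+1}(x)}$ from $\tilde U$. This changes it by at most $Ce^{-\rho_k/4}$ and leaves a product across the bond $x$. The state $U_k|s\rangle$ has Schmidt rank at most $2^{2r+1}$ across this bond. So for every $r\ge\ell_x$, the Schmidt weight beyond rank $2^{2r+1}$ is at most $Ce^{-cr}$. By (S3), $S_{[1,x]}\le C\ell_x$ for all eigenstates at once, and $\ell_x$ has bounded moments.

Next fix a large $k$. The bonds adjacent to $x$ all have $R_b>\rho_k$ with probability at least $(1+\rho_k)^{-2a}$. This is more than twice the bound (S5). So with probability at least $c$ we have both $J_k(x)=\{x\}$ and $k(x)\le k$.

On this event $\tau^z_x$ is within $1/10$ of $U_k\sigma_x^zU_k^\dagger$, which is a spin component at $x$. Since $\tau_x^z=\pm1$ in every eigenstate, the polarization is at least $9/10$. Finally, $\|\omega_{x,1}-\frac12\mathbb 1\|_1$ equals the polarization, so $\mathcal E_1\ge c$. ∎

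## IV. Entanglement produced by one pulse

The operator $B_\gamma G$ is a version of the circular Rosenzweig–Porter ensemble [20]. We follow its resolvent along characteristics, as in Refs. [21,22]. We then take a union bound over weakly entangled states, in the spirit of Ref. [23]. Nothing is assumed about $G$. All constants in this section are universal.

**Proposition 4.** *Let $F=B_\gamma G$ act on $n\ge2$ spins, with $G$ a fixed unitary. Let $0<h\le\gamma^2n^{-3}$ and $|A|\le n/2$. Let $\psi$ be either*

*(a) a uniformly chosen eigenstate of $F$, or*

*(b) the state $F^t\chi$, with $\chi$ uniform in a fixed orthonormal basis and $t$ drawn from $p_h$.*

*Put $r=\lfloor2^{|A|}h^4n^{-5}\rfloor$. Then the Schmidt weights of $\psi$ across $A$ satisfy $\mathbb E\pi_r\le C/n$. Consequently,*
$$\mathbb E\,S_A\ge|A|\ln2-C_*\ln\tfrac1h,\tag{S6}$$
$$\sum_x\mathbb E\|\omega_{x,\ell}-2^{-\ell}\mathbb 1\|_1^2\le6C_*\ell\ln\tfrac1h\qquad(n\ge6\ell).\tag{S7}$$

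*Proof.* Put $D=2^n$. For the bound on $\pi_r$ we may assume that $n$ is large and $r\ge1$. Then
$$Dh^4\ge n^5\sqrt D.\tag{S8}$$

**Step 1: the mean resolvent.** For $0\le u\le\gamma$ and $|z|\le1-h$ define
$$Y_u(z)=(1-zB_uG)^{-1},\qquad M=2Y-1,\qquad g(u,z)=\mathbb E\,\overline{\rm tr}M_u(z).$$
Then $\|Y\|\le1/h$, and $Y$ is an $h^{-2}$-Lipschitz function of $B_u$ in the HS norm. The Hermitian part of $M$ is
$${\rm Re}\,M=(1-|z|^2)YY^\dagger>0 .$$
By Lemma 1, $\mathbb E|\overline{\rm tr}M-g|\le Ch^{-2}/D$.

Fix $z$ with $|z|=1-h$. Solve $\dot z_u=\frac12z_ug(u,z_u)$ backwards from $z_\gamma=z$. Since ${\rm Re}\,g>0$, the modulus $|z_u|$ increases with $u$, so the solution stays in the disc $|z_u|\le1-h$.

Write $F_u=B_uG$. Itô's formula and the identity $zF_uY=Y-1$ give
$$dY_u(z_u)=iY\,dW\,(Y-1)+\Big(\frac{\dot z_u}{z_u}-\frac12\overline{\rm tr}M\Big)Y(Y-1)\,du .$$
The bracket equals $\frac12(g-\overline{\rm tr}M)$. Taking expectations and using (S8), we find for all $u$
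$$\|\mathbb EM_u(z_u)-\mathbb EM_\gamma(z)\|\le Ch^{-4}/D\le1/2n .$$

Call $z$ *dense* if ${\rm Re}\,g(\gamma,z)\ge1/n$. For dense $z$ we have ${\rm Re}\,g(u,z_u)\ge1/2n$ along the whole curve, so $1-|z_0|\ge\gamma/8n$. Since $\|M_0(z_0)\|\le2/(1-|z_0|)$,
$$\|\mathbb EM_\gamma(z)\|\le17n/\gamma\qquad\text{for dense }z.\tag{S9}$$

**Step 2: a net.** A unit vector of Schmidt rank at most $r$ is, as a matrix, the product of two factors. One is a $2^{|A|}\times r$ isometry, and the other is an $r\times2^{n-|A|}$ matrix of HS norm one. The usual volume bound, applied to each factor, shows that these vectors have a $1/n$-net $\mathcal N$ with
$$\ln|\mathcal N|\le4r2^{n-|A|}\ln(Cn)\le4Dh^4n^{-5}\ln(Cn).\tag{S10}$$
For any state $\psi$ we then have $\sqrt{\pi_r}\le\max_{\phi\in\mathcal N}|\langle\phi|\psi\rangle|+1/n$.

**Step 3: case (a).** Place $\lceil2\pi/h\rceil$ equally spaced points on the circle $|z|=1-h$. Assign each eigenvalue $\lambda$ of $F$ to one of these points with $|1-z\lambda|\le2h$. If $\Pi_z$ projects on the eigenstates assigned to $z$, then
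$$\Pi_z\le4h\,{\rm Re}\,M_\gamma(z).$$
Taking traces, the mean fraction of eigenstates assigned to points that are not dense is at most $C/n$.

For a dense point $z$ and $\phi\in\mathcal N$, Lemma 1 and (S9) give
$${\rm Re}\langle\phi|M_\gamma(z)|\phi\rangle\le18n/\gamma,$$
except with probability $2e^{-Dh^4/8}$. By (S8) and (S10), this holds for all such pairs at once, except with probability $C/n$. Every eigenstate assigned to a dense point then has $|\langle\phi|\psi\rangle|^2\le72nh/\gamma\le72/n^2$ for all $\phi\in\mathcal N$. Hence $\mathbb E\pi_r\le C/n$.

**Step 4: case (b).** The event $t>h^{-2}$ has probability at most $C/n$. Fix $\chi$ and $t\le h^{-2}$. The function $\langle\phi|F^t|\chi\rangle$ is $t$-Lipschitz in $B_\gamma$. It is therefore within $1/n$ of its mean, except with probability $4e^{-Dh^4/8n^2}$. A union bound over $\mathcal N$ gives
$$\mathbb E\,\pi_r(F^t\chi)\le2\|(\mathbb EF^t)\chi\|^2+C/n .$$

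Now average over $\chi$ and $t$. By Parseval's identity,
$$\sum_tp_h(t)\,\overline{\rm tr}\,|\mathbb EF^t|^2=\int_0^{2\pi}\frac{d\theta}{2\pi}\,(1-|z|^2)\,\overline{\rm tr}\,|\mathbb EY_\gamma(z)|^2,\qquad z=(1-h)e^{i\theta}.$$
For dense $z$, the integrand is at most $2h(9n/\gamma)^2\le C/n$, by (S9). For the other $z$ it is at most ${\rm Re}\,g(\gamma,z)<1/n$, by Jensen's inequality. Again $\mathbb E\pi_r\le C/n$.

**Step 5: consequences.** If $r\ge1$, then (S6) follows from (S3) and $\ln\frac1h\ge3\ln n$. If $r=0$, its right side is negative once $C_*$ is large enough.

Let $A$ be a union of disjoint windows of length $\ell$. By subadditivity, the entropy deficits $\ell\ln2-S(\omega_{x,\ell})$ of these windows sum to at most $|A|\ln2-S_A$. By Pinsker's inequality, $\|\omega_{x,\ell}-2^{-\ell}\mathbb 1\|_1^2$ is at most twice the deficit. For $n\ge6\ell$, all windows can be sorted into $3\ell$ such unions, each with $|A|\le n/2$. This gives (S7). ∎

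## V. Eigenstates for $a\ge1$

Let $R_{\max}=\max_bR_b$. Condition on everything except the pulse on the whole chain, and apply Proposition 4(a) with $n=L$ and $h=\gamma^2L^{-3}$. Then
$$\ln\tfrac1h=4R_{\max}+4\ln\tfrac1{f(L)}+3\ln L\le4R_{\max}+4\varepsilon L+o(L).\tag{S11}$$

*Proof of Theorem 1(ii).* For $a>1$,
$$\mathbb ER_{\max}\le\int_0^\infty\min\{1,L(1+r)^{-a}\}\,dr\le CL^{1/a}=o(L).$$
Insert this and (S11) into (S6) and (S7). ∎

*Proof of Theorem 1(iii).* We may take $\delta<1/2$. Put $\delta'=\delta/16C_*$. The event $R_{\max}\le\delta'L$ has probability tending to $e^{-1/\delta'}$. On it, by (S6) and (S11), the nonnegative deficit $\frac L2\ln2-\bar S$ has conditional mean at most $\delta L/4+o(L)$. By Markov's inequality, it is at most $\delta L$ with conditional probability at least $1/2$.

Next consider the event that exactly one bond has $R_b>L$, that this bond is within $\delta L/2$ of the centre, and that it has $R_b>(K+5)L$. Its probability tends to $\delta/(e(K+5))$.

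On this event, Lemma 3 with $n=r=L$ gives ${\rm gap}(F)\ge e^{-(K+1)L}$. By (S1), cutting the weak bond changes $F$ by at most $e^{-(K+4)L}$. Both statements hold except with conditional probability $Ce^{-L}$.

By (S2), every eigenstate is then within $8e^{-3L}$ of a product state across the weak bond. Such a state has Schmidt rank at most $2^{\delta L/2+1}$ across the centre. By (S3), $\bar S\le\delta L\ln2+C\le\delta L$ for large $L$. ∎

## VI. Dynamics

In the eigenbasis of $F$, the memory $m_x(h)$ is a sum of the squared matrix elements $|\langle\psi_\alpha|\sigma^\mu_x|\psi_\beta\rangle|^2/2^L$. Each is multiplied by the weight
$${\rm Re}\frac{1-q}{1-qe^{i(\theta_\alpha-\theta_\beta)}}=1-\frac{(1+q)v}{(1-q)^2/q+2v},\qquad v=1-\cos(\theta_\alpha-\theta_\beta).$$
This weight lies in $[0,1]$, equals $1$ for $\alpha=\beta$, and decreases with $q$. So $0\le m_x(h)\le3$, and $m_x(h)$ decreases as $h\to0$. Keeping only $\alpha=\beta$ gives $\bar m_L(h)\ge\mathcal E_1$. With Theorem 1(i), this proves the first claim of Theorem 2.

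**Islands.** Now let $a\ge1$, assume (1), and fix $N\ge1$. A *$\rho$-island* is an interval $J$ with three properties:

- its length satisfies $N\rho^a\le|J|\le5N\rho^a$;
- all bonds inside it have $R_b\le\rho$;
- the two bonds at its ends have $R_b>10\rho$.

Put $n=|J|$ and $h_\rho=e^{-9\rho}$. For $\rho\ge\rho_0(N)$, condition (1) gives $f(n)\ge e^{-\rho}$, and also $n^3\le e^\rho$. Hence $\gamma_J\ge e^{-4\rho}$, and Proposition 4 applies to $F_J$ with $h=h_\rho$.

Let $F_{\rm cut}$ be $F$ with the two end bonds cut. By (S1),
$$\sum_tp_{h_\rho}(t)\,\mathbb E_R\|F^t-F_{\rm cut}^t\|\le Ch_\rho^{-1}e^{-10\rho}=Ce^{-\rho}.\tag{S12}$$

Islands occur at every scale. Put $\ell=\lceil N\rho^a\rceil$. Require that exactly one bond in each of $[x-2\ell,x-\ell)$ and $(x+\ell,x+2\ell]$ has $R_b>10\rho$, and that all other bonds in $[x-2\ell,x+2\ell]$ have $R_b\le\rho$. Then $x$ lies in a $\rho$-island, at distance at least $\ell$ from its ends. As $\rho\to\infty$, the probability of this event tends to
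$$N^2\,10^{-2a}e^{-4N}>0.\tag{S13}$$

*Proof of Theorem 2, continued.* Let $J$ be a $\rho$-island. For each $\mu$, apply Proposition 4(b) to $F_J$, using the product eigenbasis of the operators $\sigma^\mu_x$. The autocorrelation of $\sigma_x^\mu$ is the average over this basis of $\pm\langle\sigma_x^\mu(t)\rangle$. It is therefore at most the average of $\|\omega_{x,1}-\frac12\mathbb 1\|_1$. By (S7), the Cauchy–Schwarz inequality and (S12),
$$\frac1n\sum_{x\in J}\mathbb E_R\,m_x(h_\rho)\le C\sqrt{\rho/n}+Ce^{-\rho}\le CN^{-1/2}.\tag{S14}$$
Here we used $n\ge N\rho$ and took $\rho_0\ge\ln N$. The constant $C$ does not depend on $N$.

Extend the bonds to an independent sequence on $\mathbb Z$. Consider the event that $x$ lies in a $\rho$-island for infinitely many integers $\rho$. It has positive probability by (S13). It is unaffected by changing finitely many $R_b$, so it has probability one by Kolmogorov's zero–one law.

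We can therefore choose $\rho_1$ so that, with probability at least $1-1/N$, the site $x$ lies in a $\rho$-island with integer $\rho\in[\rho_0,\rho_1]$.

Two islands are either nested or disjoint. Otherwise the one with the smaller $\rho$ would contain an end bond of the other. So the maximal islands with $\rho$ in this range partition the sites that they cover. Apply (S14) to each of them, and use $m_x(h)\le m_x(h_\rho)$ for $h\le h_{\rho_1}$. The sites near the ends of the chain contribute $o(1)$. We obtain
$$\limsup_{L\to\infty}\bar m_L(h)\le CN^{-1/2}+3/N\qquad(h\le h_{\rho_1}).$$
Since $N$ is arbitrary, $m(a)=0$.

For the last claim, let $\varepsilon=0$ and keep the islands as defined for $a=1$. The estimate (S14) does not involve the law of the bonds. The covering probability depends on finitely many bonds, so it is continuous in $a$. Hence $\limsup_{a\to1}m(a)\le CN^{-1/2}+3/N$ for every $N$. ∎

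*Proof of Theorem 3.* For $j=0,1,\dots$, let $d_j$ be the distance from the centre to the first bond on its right with $R_b>\ln t+j$. If there is no such bond, let $d_j$ be the distance to the end of the chain. Then $\mathbb Ed_j\le(1+\ln t+j)^a$.

With this bond cut, the evolved state has Schmidt rank at most $2^{d_j}$ across the centre. By (S1), the cut changes the state by at most $e^{-j}X_b$. So the Schmidt weight beyond rank $2^{d_j}$ has conditional mean at most $Ce^{-j}$. By (S3),
$$\mathbb ES(t)\le C+C\,\mathbb Ed_0+C\sum_{j\ge0}e^{-j}\,\mathbb Ed_{j+1}\le C(1+\ln t)^a .$$

For the lower bound, take $N=200$ and $\rho=\frac19\ln\frac1h$. By (S13), with probability at least $c$ the centre lies in a $\rho$-island and splits it into two parts. The smaller part $A$ has at least $N\rho^a$ sites. For small $h$, the rank in Proposition 4 then satisfies
$$\ln r\ge|A|\ln2-37\rho\ge c\rho^a .$$

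Under $F_{\rm cut}$, the Schmidt weights across the centre are those of the island alone. So $\pi_r$ has mean at most $C/n$. The quantity $\pi_r$ is a $2$-Lipschitz function of the state. By (S12), its mean under $F$ is therefore at most $C/n+Ce^{-\rho}\le1/2$. The lower bound in (S3) now gives a mean entropy of at least $c\rho^a$. ∎
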